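\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{hypa}{(H1)}
\newtheorem*{hypb}{(H2)}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand\RR{\mathbb{R}}
\newcommand\e{\mathrm{e}}
\newcommand\dd{\,\mathrm{d}}

\title{Global convergence towards the self-similar profiles of the Lifshitz--Slyozov--Wagner equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lifshitz--Slyozov--Wagner equation is the classical mean-field model of Ostwald ripening. It has a one-parameter family of self-similar solutions. Niethammer and Pego showed that convergence to one of the non-smooth ones requires the initial distribution to be regularly varying at the end of its support, and conjectured that this condition is sufficient. We prove their conjecture for every exponent, with no smallness or regularity assumption. We also prove convergence to the smooth profile predicted in 1961 for all data in the Gumbel class, compactly supported or not. This includes exponential, Gaussian and log-normal tails. The results cover diffusion-controlled and interface-controlled kinetics, as well as the model with finite supersaturation. In self-similar variables the equation contains an unknown function of time. We compare the solution with a time-dependent pseudo-equilibrium built on that function, and show that the comparison obeys a maximum principle.
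\end{abstract}

\section{Introduction}

\subsection{Brief model description}

In the late stage of a first-order phase transition, the new phase consists of many particles which exchange matter through the surrounding medium. Large particles grow, small ones dissolve, and the typical size increases. This is Ostwald ripening. Lifshitz and Slyozov \cite{LS} and Wagner \cite{Wa} described it by a transport equation for the distribution $f(t,x)$ of particle sizes:
\begin{equation}\label{eq_LSW}
\left\{\begin{array}{l}
\partial_t f+\partial_x\big((\kappa(t)x^\nu-1)f\big)=0,\qquad t>0,\quad x>0,\smallskip\\
\delta\,\kappa(t)+\int_0^\infty x^m f(t,x)\dd x=1,\smallskip\\
f(0,\cdot)=f^0 .
\end{array}\right.
\end{equation}
Here $0<\nu<1$, $m\ge1$ and $\delta\ge0$. The mean field $\kappa$ is an unknown, determined by the conservation law on the second line.

Our reference case is diffusion-controlled growth, where $x$ is the volume of a particle and $(\nu,m)=(\frac13,1)$. Wagner's interface-controlled growth corresponds to $(\nu,m)=(\frac12,\frac32)$, with $x$ proportional to the surface area. The term $\delta\kappa$ accounts for the dissolved matter. When it is neglected, that is for $\delta=0$, one speaks of the Lifshitz--Slyozov--Wagner (LSW) equation.

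The datum $f^0$ is a finite non-negative measure on $(0,\infty)$. A \emph{solution} is a locally bounded function $\kappa\ge0$ such that the image $f(t)$ of $f^0$ by the flow of
\[
\dot x=v(t,x):=\kappa(t)x^\nu-1
\]
satisfies the conservation law, particles being removed when they reach $x=0$. We refer to \cite{CG,La,NP05} for existence and uniqueness in the classical cases. Our results apply to any solution. We write
\[
w(t,x)=f(t)\big((x,\infty)\big),\qquad M_j(t)=\int x^jf(t,\mathrm dx),\qquad \kappa_*=\frac{M_{m-1}}{M_{m-1+\nu}},
\]
and we call $x_+(t)\in[0,\infty]$ the end of the support of $f(t)$. We set $w^0=w(0,\cdot)$ and $x^0_+=x_+(0)$. For almost every $t$ such that $f(t)\ne0$,
\begin{equation}\label{eq_mass}
\dot M_m=mM_{m-1+\nu}\,(\kappa-\kappa_*).
\end{equation}
When $\delta=0$ this gives $\kappa=\kappa_*$ almost everywhere, and we choose this version of $\kappa$.

\subsection{Self-similar solutions}

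Let $\delta=0$, and let $\ell(t)$ be a characteristic lying above all the particles. We set
\begin{equation}\label{eq_var}
\tau=\ln\ell(t),\qquad \xi=\frac{x}{\ell(t)},\qquad \omega(\tau,\xi)=\ell(t)^m\,w(t,x).
\end{equation}
Using $\kappa\ell^\nu=1+\dot\ell$, we find
\begin{equation}\label{eq_omega}
\partial_\tau\omega-\psi(\xi)\big(a(\tau)+g(\xi)\big)\partial_\xi\omega=m\,\omega,\qquad m\int_0^1\xi^{m-1}\omega\dd\xi=1,
\end{equation}
where
\begin{equation}\label{eq_psig}
\psi(\xi)=\frac{1-\xi^\nu}{\nu},\qquad g(\xi)=1-\frac{1-\xi}{\psi(\xi)},\qquad a=\nu-1+\frac{\nu}{\dot\ell}.
\end{equation}
The function $g$ decreases from $1-\nu$ to $0$ on $[0,1]$. If $a$ is a constant $\theta$, the stationary solution of \eqref{eq_omega} is
\begin{equation}\label{eq_W}
W_\theta(\xi)=C_\theta\exp\left(-m\int_0^\xi\frac{\mathrm d\xi'}{\psi(\xi')(\theta+g(\xi'))}\right).
\end{equation}
It is extended by $0$ beyond the first zero of $\psi\,(\theta+g)$, and $C_\theta$ is fixed by the mass. For each $\theta\ge0$ this yields a self-similar solution of \eqref{eq_LSW}, with
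\[
\ell(t)=\ell_\theta\,t,\qquad \kappa(t)=\kappa_\theta\,t^{-\nu},\qquad
\ell_\theta=\frac{\nu}{1+\theta-\nu},\qquad \kappa_\theta=\frac{1+\ell_\theta}{\ell_\theta^{\,\nu}}.
\]
For $\theta>0$ the profile vanishes like $(1-\xi)^p$, with $p=m/\theta$. The profile $W_0$ vanishes faster than any power.

It was predicted in \cite{LS,Wa} that $W_0$ is the universal limit. The situation is more delicate, because the limit depends on the distribution of the largest particles \cite{GMS,NP99}. In the reference case and for compactly supported data, Niethammer and Pego \cite{NP99} proved that convergence to $W_{m/p}$ requires $w^0$ to be regularly varying with index $p$ at the end of its support. They found a dense set of data with no self-similar limit, and conjectured that their necessary condition is sufficient. The case $\delta>0$ is studied in \cite{NP01}, and formal asymptotics for unbounded supports are given in \cite{Ve}.

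The closest earlier results on sufficiency all concern compactly supported data. Conditional stability theorems appear in \cite{NP99}. Niethammer and Vel\'azquez proved global stability for small $p$ \cite{NV1}, and gave a criterion for convergence to $W_0$ together with a local stability theorem \cite{NV2}. Conlon and Niethammer \cite{CN} proved a weak, time-averaged form of global stability. Besides, Conlon \cite{Co} obtained bounds on the coarsening rate, and global convergence is known for several simplified models \cite{CP,CN,CD}. As far as we know, the conjecture has remained open for \eqref{eq_LSW} itself, and so has convergence to $W_0$ from data far from that profile.

\subsection{Main results}

We use one or the other of the following hypotheses. Both bear only on the largest particles.

\begin{hypa}
We have $x_+^0<\infty$, and there is $p\in(0,\infty)$ such that
\[
\lim_{s\downarrow0}\frac{w^0(x^0_+-\lambda s)}{w^0(x^0_+-s)}=\lambda^p\qquad\text{for all }\lambda>0.
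\]
In this case we set $\theta=m/p$.
\end{hypa}

\begin{hypb}
The end point $x_+^0$ is finite or infinite, and there is a positive function $b$ such that
\[
\lim_{x\uparrow x_+^0}\frac{w^0(x+u\,b(x))}{w^0(x)}=\e^{-u}\qquad\text{for all }u\in\RR.
\]
In this case we set $\theta=0$.
\end{hypb}

\begin{rem}
These are the Weibull and Gumbel classes of extreme value theory. Hypothesis \textbf{(H2)} holds for exponential, Gaussian, stretched exponential and log-normal tails. It also holds for tails such as $\exp(-(x_+^0-x)^{-\gamma})$ with $\gamma>0$. The measure $f^0$ need not have a density.
\end{rem}

Equation \eqref{eq_omega} is not autonomous, and we do not know how to estimate the distance from $\omega$ to $W_\theta$ directly. Berry, Lepoutre and Mateos Gonz\'alez \cite{BLM} met this obstacle in an age-structured model of subdiffusion. They compared the rescaled solution with a time-dependent ``pseudo-equilibrium'', and showed separately that the latter tends to the stationary profile. They obtained a sign in the comparison by using mass conservation to subtract a constant. Both ideas have analogues below, and we borrow their terminology.

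\begin{defn}\label{def_pseudo}
The \emph{pseudo-equilibrium} of \eqref{eq_omega} is $W(\tau,\cdot)=W_{a(\tau)}$. We compare $\omega$ with it through
\[
\varrho=-\frac1m\,\psi\,(a+g)\,\partial_\xi\ln\omega,
\]
which equals $\partial_\xi\ln\omega/\partial_\xi\ln W$ wherever $\omega$ and $W$ are positive.
\end{defn}

In \cite{BLM} the motion of the pseudo-equilibrium is known in advance, and the comparison is made in relative entropy. Here $a$ is part of the unknown. The new ingredient is a maximum principle. On the one hand, the monotonicity of $\varrho$ in $\xi$ determines the direction in which $a$ moves. On the other hand, $\varrho$ is monotone whenever $a$ reaches an extreme value. This leads to our main theorem.

\begin{thm}\label{thm_main}
Let $\delta=0$, $0<\nu<1$ and $m\ge1$. Assume \textbf{(H1)} or \textbf{(H2)}. Then, as $t\to\infty$,
\[
t^\nu\kappa(t)\longrightarrow\kappa_\theta,\qquad
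(\ell_\theta t)^m\,w(t,\ell_\theta t\,\xi)\longrightarrow W_\theta(\xi).
\]
The second limit holds uniformly in $\xi\ge0$ and in $L^1(\xi^{m-1}\mathrm d\xi)$. If $x_+^0<\infty$, then also $x_+(t)/t\to\ell_\theta$.
\end{thm}

Together with the necessary condition of \cite{NP99}, this determines, in the reference case, which compactly supported data are attracted by each $W_\theta$ with $\theta>0$.

When $\delta>0$ all the particles may dissolve, so that a further assumption is needed.

\begin{thm}\label{thm_LS}
Let $\delta>0$. Assume \textbf{(H1)} or \textbf{(H2)}, and $\limsup_{t\to\infty}x_+(t)=\infty$. Then the conclusions of Theorem \ref{thm_main} hold.
\end{thm}

The extra assumption is necessary for these conclusions. It is automatic if $x_+^0=\infty$, since $v\ge-1$. In the reference case we obtain the law predicted by Lifshitz and Slyozov.

\begin{cor}\label{cor_LS}
Let $(\nu,m)=(\frac13,1)$ and $\delta\ge0$. Let $f^0$ have unbounded support and satisfy \textbf{(H2)}. Then the critical volume $\kappa(t)^{-3}$ is equivalent to $4t/27$, and for $0\le r<1$,
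\[
\frac{w(t,r^3t/2)}{w(t,0)}\xrightarrow[t\to\infty]{}\frac{\e^{-r/(1-r)}}{(1-r)^{5/3}(1+r/2)^{4/3}}.
\]
\end{cor}

\subsection{Outline of the paper}

Section \ref{sec_lag} gives a priori estimates along characteristics. They show that the rescaled solution accumulates on a compact class of eternal solutions. In Section \ref{sec_pseudo} we compare eternal solutions with their pseudo-equilibrium, and prove that the class has a single element. Theorems \ref{thm_main} and \ref{thm_LS} are deduced in Section \ref{sec_conv}.

The positive constants $c$ and $C$ may depend on the solution, but not on time or on the particle under consideration. We write $A\asymp B$ for $cB\le A\le CB$. A dot denotes a derivative in $t$.

\section{Lagrangian structure}\label{sec_lag}

In this section $\delta\ge0$, one of \textbf{(H1)} and \textbf{(H2)} holds, and $f(t)\neq0$ for all $t$.

\subsection{Labelling the particles}

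We rely on a classical representation. There are $c_0>0$ and a positive function $b\in C^1([0,x_+^0))$ such that, as $x\uparrow x_+^0$,
\[
w^0(x)\sim c_0\exp\left(-\int_0^x\frac{\mathrm dx'}{b(x')}\right)\to0,\qquad b'(x)\to-\frac\theta m.
\]
Under \textbf{(H1)} this is the smooth variation theorem \cite[Theorem 1.8.2]{BGT}. Under \textbf{(H2)} it is the theorem of Balkema and de Haan \cite{BdH}, see also \cite[Proposition 1.4]{Re}. There $b$ is absolutely continuous, and a local mollification makes it $C^1$.

Solving $z'=m\,b(z)$, we obtain a number $\sigma_*$ and a $C^2$ bijection $z:[\sigma_*,\infty)\to[0,x_+^0)$, with $z'>0$, such that
\begin{equation}\label{eq_label}
\bar\mu(\sigma):=w^0(z(\sigma))\sim\e^{-m\sigma},\qquad \frac{z''(\sigma)}{z'(\sigma)}\to-\theta\qquad\text{as }\sigma\to\infty.
\end{equation}
We call $\sigma$ the label of the particle of initial size $z(\sigma)$. Let $x(t,\sigma)$ be its size at time $t$, set to $0$ after it has vanished. Let $\sigma_0(t)$ be the label which vanishes at time $t$. Thus $x>0$ exactly when $\sigma>\sigma_0(t)$, and
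\begin{equation}\label{eq_wmu}
w(t,x(t,\sigma))=\bar\mu(\sigma)\qquad\text{for }\sigma\ge\sigma_0(t).
\end{equation}
For $\sigma>\sigma_0(t)$ we define
\[
y=\partial_\sigma x=z'(\sigma)\exp\left(\int_0^t\partial_xv(s,x(s,\sigma))\dd s\right),\qquad \chi=-\partial_\sigma\ln y.
\]
On bounded time intervals, $-1\le v\le-\frac12$ near $x=0$. Along a particle which vanishes at time $T$ we therefore have $\partial_xv=O((T-t)^{\nu-1})$, which is integrable. Hence $y$ is positive and continuous up to the curve $\sigma=\sigma_0(t)$. From $x(t,\sigma_0(t))=0$ and $v(t,0)=-1$ we get
\begin{equation}\label{eq_s0}
\dot\sigma_0(t)=\frac1{y(t,\sigma_0(t))}.
\end{equation}

\begin{lem}\label{lem_die}
We have $\sigma_0(t)\to\infty$ as $t\to\infty$.
\end{lem}

\begin{proof}
Otherwise two labels $\sigma<\sigma'$ survive forever, with sizes $X(t)<X'(t)$. Since $(X')^m\bar\mu(\sigma')\le M_m\le1$, both sizes are bounded. Therefore $\frac{\mathrm d}{\mathrm dt}(X'-X)\ge c\,\kappa\,(X'-X)$, and this forces $\int_0^\infty\kappa<\infty$. But then $X'(t)\le X'(0)+C\int_0^\infty\kappa-t$ becomes negative.
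\end{proof}

\subsection{Distortion of the flow}

The next bound does not depend on $\kappa$. Its lower half expresses the concavity of the flow, which is exploited in \cite{Co,CN}. Its upper half is a Koebe-type estimate from the sign of the Schwarzian derivative, a standard tool of one-dimensional dynamics \cite{dMvS}. Sign conditions on third derivatives of the velocity also appear in \cite{CN}.

\begin{lem}\label{lem_dist}
Let $\varepsilon(t)=\sup_{\sigma\ge\sigma_0(t)}|z''/z'+\theta|$, which tends to $0$. For $\sigma>\sigma_0(t)$,
\begin{equation}\label{eq_dist}
\theta-\varepsilon(t)\le\chi(t,\sigma)\le\theta+3\varepsilon(t)+\frac2{\sigma-\sigma_0(t)}.
\end{equation}
\end{lem}

\begin{proof}
We have $\chi=\beta-z''/z'$, where
\[
\beta(t,\sigma)=-\int_0^t\partial_x^2v(s,x(s,\sigma))\,y(s,\sigma)\dd s\ge0.
\]
This gives the lower bound. From $\partial_\sigma y=(z''/z'-\beta)y$ we compute
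\[
\partial_t\Big(\partial_\sigma\beta-\frac{z''}{z'}\beta+\frac{\beta^2}2\Big)=-y^2\,\partial_x^3v\le0.
\]
The bracket vanishes at $t=0$. Hence, at time $t$, we have $\partial_\sigma\beta\le-\frac12\beta(\beta-2\varepsilon)$ on $(\sigma_0,\infty)$. If $\beta(t,\sigma)>2\varepsilon$, then $\beta>2\varepsilon$ on $(\sigma_0,\sigma]$, and $\partial_\sigma(\beta-2\varepsilon)^{-1}\ge\frac12$ there. Thus $\beta\le2\varepsilon+2/(\sigma-\sigma_0)$.
\end{proof}

For $u\ge0$ and $j\ge0$ we write
\[
x_u(t)=x(t,\sigma_0(t)+u),\qquad y_u(t)=y(t,\sigma_0(t)+u),\qquad I_j(t)=m\int_0^\infty x_u^j\,\e^{-mu}\dd u.
\]

\begin{lem}\label{lem_shape}
For $t$ large and $0<u\le1$,
\begin{equation}\label{eq_shape}
x_u\ge\frac{u\,x_1}2,\qquad y_u\le\frac{2x_u}u,\qquad \dot\sigma_0\le\frac{2u}{x_u}.
\end{equation}
Moreover $x_u\le3\e^{u/2}x_1$ for all $u\ge0$. For $0\le j\le m$ we have, as $t\to\infty$,
\begin{equation}\label{eq_mom}
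M_j\sim\e^{-m\sigma_0}I_j,\qquad I_j\asymp x_1^j.
\end{equation}
\end{lem}

\begin{proof}
Once $\varepsilon\le\frac12$, the function $u\mapsto\e^{-u/2}y_u$ is non-increasing. In particular $y_{u'}\le2y_u$ for $0\le u\le u'\le1$. Since $x_u=u\int_0^1y_{us}\dd s$, this and \eqref{eq_s0} give \eqref{eq_shape}. For $u\ge1$ we have $y_u\le2\e^{(u-1)/2}x_1$. The bound on $x_u$ follows, and then $I_j\asymp x_1^j$.

Finally $M_0=\bar\mu(\sigma_0)$, and $M_j=\int_0^\infty\partial_u(x_u^j)\,\bar\mu(\sigma_0+u)\dd u$ for $j>0$. We conclude with \eqref{eq_label} and an integration by parts.
\end{proof}

\subsection{The coarsening rate}

Until the end of Section \ref{sec_lag} we assume that
\begin{equation}\label{eq_A}
M_m(t)\to1,\qquad \frac{\kappa(t)}{\kappa_*(t)}\to1\qquad\text{as }t\to\infty.
\end{equation}
This is trivial for $\delta=0$. For $\delta>0$ it is proved in Subsection \ref{ssec_LS}. By \eqref{eq_mom} it implies, for large $t$,
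\begin{equation}\label{eq_scale}
x_1\asymp\e^{\sigma_0},\qquad\kappa\asymp\e^{-\nu\sigma_0}.
\end{equation}
We first check that the sizes do not concentrate around a single value.

\begin{lem}\label{lem_h}
The function $h=y_1/x_1$ satisfies $\liminf_{t\to\infty}h(t)>0$.
\end{lem}

\begin{proof}
This function is positive and locally Lipschitz. At the label $\sigma_0+1$ and for large $t$, we have $\chi\le\theta+4$ and $h\le2$. Hence, almost everywhere,
\begin{equation}\label{eq_h}
\frac{\mathrm d}{\mathrm dt}\ln h=\partial_xv-\frac v{x_1}-\dot\sigma_0\,(\chi+h)
\ge\frac{1-(1-\nu)\kappa x_1^\nu}{x_1}-(\theta+6)\,\dot\sigma_0.
\end{equation}
Fix $\eta\in(0,1)$ so small that $(1-\nu)\e^{m\eta}<1-\frac\nu2$ and $4\eta(\theta+6)<\frac\nu4$. The upper bound in \eqref{eq_dist} gives $y_u\le C_\eta y_1$ for $\eta\le u\le1$, so that
\[
x_\eta\ge(1-C_\eta h)\,x_1.
\]
As $x^{m-1}$ is non-decreasing in the label, the labels above $\sigma_0+\eta$ carry at least the fraction $\bar\mu(\sigma_0+\eta)/\bar\mu(\sigma_0)$ of $M_{m-1}$. Therefore
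\[
\kappa_*\le\frac{\bar\mu(\sigma_0)}{\bar\mu(\sigma_0+\eta)}\,x_\eta^{-\nu}=(1+o(1))\,\e^{m\eta}x_\eta^{-\nu}.
\]
By \eqref{eq_A} and \eqref{eq_shape}, there are thus $h_0>0$ and $t_1$ such that $t\ge t_1$ and $h(t)\le h_0$ imply
\[
(1-\nu)\kappa x_1^\nu\le1-\frac\nu2,\qquad\dot\sigma_0\le\frac{4\eta}{x_1}.
\]
The right-hand side of \eqref{eq_h} is then positive. Consequently $h\ge\min(h_0,h(t_1))$ on $[t_1,\infty)$.
\end{proof}

\begin{prop}\label{prop_rate}
There is $K\ge1$ such that, for large $t$,
\begin{equation}\label{eq_K}
|\sigma_0(t)-\ln t|\le K,\qquad \frac1K\le t^\nu\kappa(t)\le K,\qquad \frac tK\le y_u(t)\le Kt\quad\text{for }0<u\le1.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq_shape} and \eqref{eq_scale}, $\dot\sigma_0\le C\e^{-\sigma_0}$. Hence $\e^{\sigma_0(t)}\le Ct$.

Conversely, define $t'$ by $\sigma_0(t')=\sigma_0(t)+\frac12$, and follow the label $\sigma=\sigma_0(t)+1$ during $[t,t']$. It satisfies $x\asymp\e^\sigma$ and $y\le C\e^\sigma$, and
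\[
\partial_t\ln y=\nu\kappa x^{\nu-1}\ge c\,\e^{-\sigma}.
\]
At time $t$ we have $y\ge c\,\e^\sigma$, by Lemma \ref{lem_h}. Thus $t'-t\le C\e^{\sigma_0(t)}$. Summing a geometric series gives $t\le C\e^{\sigma_0(t)}$. This proves the first two estimates. The lower bound on $y_u$ follows from $y_u\ge y_1/2=hx_1/2$.

For the upper bound we follow the same label until it vanishes, at a time $T\le Ct$. On $[t,T]$ we have $\kappa\le Ct^{-\nu}$, so there is a constant $\eta>0$ such that $v\le-\frac12$ for $x\le\eta t$. Then
\[
\int_t^T\partial_xv\dd s\le Ct^{-\nu}\Big((\eta t)^{\nu-1}T+2\int_0^{\eta t}x^{\nu-1}\dd x\Big)\le C.
\]
Hence $y_0(T)\le Cy_1(t)\le CT$. We conclude with $y_u\le2y_0$.
\end{proof}

\subsection{Eternal solutions}

The equation of the characteristics is invariant under the scaling
\begin{equation}\label{eq_scaling}
x^\lambda(t,\sigma)=\frac{x(\lambda t,\sigma+\ln\lambda)}\lambda,\qquad
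\sigma_0^\lambda(t)=\sigma_0(\lambda t)-\ln\lambda,\qquad
\kappa^\lambda(t)=\lambda^\nu\kappa(\lambda t).
\end{equation}
The next definition collects the properties which survive as $\lambda\to\infty$. We keep the notation $y$, $\chi$, $x_u$, $y_u$, $I_j$. From now on $K$ is fixed.

\begin{defn}\label{def_eternal}
An \emph{eternal solution} is a triple of continuous functions $x(t,\sigma)\ge0$, $\sigma_0(t)$, $\kappa(t)$, defined for $t>0$ and $\sigma\in\RR$, with the following properties.
\begin{itemize}
\item[(i)] The function $\sigma_0$ is increasing, and $x>0$ exactly when $\sigma>\sigma_0(t)$. In that region $\partial_tx=\kappa x^\nu-1$, the function $x(t,\cdot)$ is $C^1$, and $\ln y(t,\cdot)$ is locally Lipschitz.
\item[(ii)] For all $t>0$ we have $\e^{-m\sigma_0}I_m=1$ and $\kappa=I_{m-1}/I_{m-1+\nu}$, and \eqref{eq_K} holds.
\item[(iii)] For all $t>0$ and almost all $\sigma>\sigma_0(t)$,
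\begin{equation}\label{eq_chi}
\theta\le\chi(t,\sigma)\le\theta+\frac2{\sigma-\sigma_0(t)}.
\end{equation}
\end{itemize}
Its tail function is given by $w(t,x(t,\sigma))=\e^{-m\sigma}$ for $\sigma\ge\sigma_0(t)$, and $w=0$ beyond $x_+(t)=\sup_\sigma x(t,\sigma)$.
\end{defn}

\begin{prop}\label{prop_compact}
Every sequence $\lambda_n\to\infty$ has a subsequence along which \eqref{eq_scaling} converges locally uniformly to an eternal solution. The set of eternal solutions is invariant under \eqref{eq_scaling}, and compact for locally uniform convergence.
\end{prop}

\begin{proof}
For large $t$ we have $\dot\sigma_0\asymp1/t$, $x_u+y_u\le Ct\e^{u/2}$ and $|\partial_tx|\le1+\kappa x^\nu$. These bounds and \eqref{eq_K} are invariant under scaling. The Arzel\`a--Ascoli theorem provides a subsequence along which $x^\lambda$ and $\sigma_0^\lambda$ converge.

By \eqref{eq_dist}, the functions $\ln y^\lambda(t,\cdot)$ are uniformly bounded and uniformly Lipschitz on compact subsets of the limiting region $\sigma>\sigma_0(t)$. So they converge too, and the limit satisfies \eqref{eq_chi}.

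The integrals $I_j$, $0\le j\le m$, converge locally uniformly in $t$ by domination. By \eqref{eq_mom} and \eqref{eq_A}, $\kappa^\lambda$ converges locally uniformly, and (ii) holds in the limit. We can then pass to the limit in the equation of the characteristics.

The same argument applies to a sequence of eternal solutions. The invariance is immediate.
\end{proof}

\begin{lem}\label{lem_eternal}
For an eternal solution, $\chi$ is continuous in $\{\sigma>\sigma_0(t)\}$, and
\begin{equation}\label{eq_bounded}
y_u(t)\le Kt\,\e^{-\theta u},\qquad x_+(t)\le K^{1/(1-\nu)}\,t.
\end{equation}
\end{lem}

\begin{proof}
For $0<s<t$ we have $y(t,\sigma)=y(s,\sigma)\exp\int_s^t\partial_xv$. As before, $y$ is continuous up to the boundary and \eqref{eq_s0} holds. Moreover, for almost every $\sigma$,
\[
\chi(t,\sigma)=\chi(s,\sigma)-\int_s^ty\,\partial_x^2v.
\]
The integral is continuous in $(t,\sigma)$. As $s\to0$ we have $\sigma_0(s)\to-\infty$, so $\chi(s,\cdot)\to\theta$ locally uniformly by \eqref{eq_chi}. Hence $\chi$ is a locally uniform limit of continuous functions.

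The bound on $y_u$ follows from $\chi\ge\theta$ and \eqref{eq_K}. For fixed $\sigma$ it gives $x(s,\sigma)\le Ks\,(\sigma-\ln s+K)$, which tends to $0$ as $s\to0$. We then integrate $\partial_t(x^{1-\nu})\le(1-\nu)Kt^{-\nu}$ from time $0$, and obtain $x^{1-\nu}\le Kt^{1-\nu}$.
\end{proof}

\begin{rem}
Eternal solutions thus have bounded support, even when $f^0$ does not.
\end{rem}

\section{Comparison with the pseudo-equilibrium}\label{sec_pseudo}

This section is devoted to the following rigidity result.

\begin{thm}\label{thm_rigid}
Every eternal solution satisfies $\kappa(t)=\kappa_\theta t^{-\nu}$ and $w(t,x)=(\ell_\theta t)^{-m}W_\theta(x/(\ell_\theta t))$.
\end{thm}

\subsection{Self-similar variables}

The function $x_+$ is a monotone limit of characteristics, hence a characteristic. When $\theta=0$ we do not yet know that it depends continuously on the solution. We therefore allow some freedom in the choice of $\ell$.

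A \emph{marked solution} is an eternal solution together with a characteristic $\ell$ on $(0,\infty)$ such that
\[
x_+(t)\le\ell(t)\le K^{1/(1-\nu)}t,\qquad\text{and}\qquad\ell=x_+\ \text{ if }\theta>0.
\]
Every eternal solution can be marked by $\ell=x_+$. The set $\mathcal K$ of marked solutions is invariant under scaling. It is also compact. Indeed the functions $\ell$ are uniformly Lipschitz, and for $\theta>0$ the constraint $\ell=x_+$ is closed, because $x_+-x_u\le Kt\,\e^{-\theta u}/\theta$.

Since $x<\ell$, we have
\begin{equation}\label{eq_q}
q:=\frac{I_{m-1+\nu}}{\ell^\nu I_{m-1}}=\frac1{\kappa\ell^\nu}\in(0,1),\qquad\dot\ell=\frac{1-q}q>0,\qquad a=\frac\nu{1-q}-1.
\end{equation}
As $\ell\asymp t$, the time $\tau=\ln\ell(t)$ runs over the whole of $\RR$. The value of $a$ at $t=1$ is a continuous function on $\mathcal K$. By scaling, the numbers
\[
\underline a=\inf_{\mathcal K}\,\inf_{\tau\in\RR}a(\tau),\qquad\overline a=\sup_{\mathcal K}\,\sup_{\tau\in\RR}a(\tau)
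\]
are therefore finite, and each is attained by some marked solution at some time.

A particle now moves according to $\partial_\tau\xi=-\psi\,(a+g)$. In the coordinate $\zeta=-\int_0^\xi\mathrm d\xi'/\psi(\xi')\in(-\infty,0)$ this reads
\begin{equation}\label{eq_zeta}
\partial_\tau\zeta=a+g.
\end{equation}
Note that $\zeta\to-\infty$ as $\xi\to1$. We regard $g$ as a function of $\zeta$, and write $g'$ and $g''$ for its derivatives in that variable.

\begin{lem}\label{lem_g}
The functions $g$, $g'$ and $g''$ are positive, and tend to $0$ as $\zeta\to-\infty$. Moreover $gg''\ge(g')^2$, and $g''/g'$ is non-decreasing in $\zeta$.
\end{lem}

\begin{proof}
In the reference case, with $r=\xi^{1/3}$, everything can be read from
\[
g=\frac{(1-r)(2+r)}3,\qquad\frac{g'}g=\frac{1+2r}{r^2(2+r)},\qquad\frac{g''}{g'}=\frac{2+r}{r^3(1+2r)}.
\]

In general, let $s=1-\xi$. Then $\psi/s=\sum_{n\ge0}c_ns^n$ with $c_0=1$, and the ratio $c_n/c_{n-1}=(n-\nu)/(n+1)$ increases with $n$. Write $g=1-s/\psi=\sum_{n\ge1}d_ns^n$, so that $c_n=\sum_{j=1}^nd_jc_{n-j}$ for $n\geq1$. Following Kaluza \cite{Ka}, we note that $d_1=c_1>0$ and
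\[
d_{n+1}=\sum_{j=1}^nd_j\Big(\frac{c_{n+1}}{c_n}\,c_{n-j}-c_{n+1-j}\Big).
\]
By induction $0\le d_n\le c_n$, and the series converges for $0\le s<1$.

Since $\partial_\zeta=\psi\,\partial_s$, each of $g$, $g'$, $g''$ is a non-zero power series in $s$, with non-negative coefficients and no constant term. This proves the first assertion. Next, $\partial_\zeta\ln s=\psi/s$ increases with $\zeta$, so $s$ is a log-convex function of $\zeta$. Powers and sums preserve log-convexity. Hence $g$ and $g'$ are log-convex, which is the second assertion.
\end{proof}

\subsection{Motion of the pseudo-equilibrium}

For a marked solution we set
\[
Y=-\partial_\sigma\zeta=\frac y{\ell\,\psi(\xi)}>0.
\]
We have $\omega=\e^{m(\tau-\sigma)}$ and $\mathrm d\xi=\psi Y\mathrm d\sigma$. The ratio of Definition \ref{def_pseudo} is therefore
\begin{equation}\label{eq_rho}
\varrho=\frac{a+g}Y.
\end{equation}
Below, integrals in $\xi$ are taken over the set where $\omega>0$.

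\begin{prop}\label{prop_a}
For a marked solution, $a$ is a $C^1$ function of $\tau$, and
\begin{equation}\label{eq_mean}
\int\xi^{m-1}(\varrho-1)\,\omega\dd\xi=0.
\end{equation}
If at some time $\varrho$ is non-decreasing in $\sigma$, then $\mathrm da/\mathrm d\tau\le0$ at that time. If it is non-increasing, then $\mathrm da/\mathrm d\tau\ge0$. In both cases, equality forces $\varrho\equiv1$.
\end{prop}

\begin{proof}
Let $\pi_j=j\xi^{j-1}\mathrm d\xi$ for $j>0$, and let $\pi_0$ be the Dirac mass at $0$. We define
\[
N_j(\tau)=m\int_{\sigma_0}^\infty\xi^j\,\e^{m(\tau-\sigma)}\dd\sigma=\int\omega\dd\pi_j.
\]
We claim that $N_j$ is $C^1$, with
\begin{equation}\label{eq_N}
\frac{\mathrm dN_j}{\mathrm d\tau}=m\int(1-\varrho)\,\omega\dd\pi_j.
\end{equation}
For $j>0$ we differentiate the first expression, using $\partial_\tau\xi=-\varrho\,\partial_\sigma\xi$. This is legitimate because $\partial_\tau\xi$ is bounded and $c\min(1,\sigma-\sigma_0)\le\xi\le1$. For $j=0$ we use $N_0=\e^{m(\tau-\sigma_0)}$ and \eqref{eq_s0}, which says that $\mathrm d\sigma_0/\mathrm d\tau$ is the value of $\varrho$ at $\xi=0$. Since $N_m=1$, identity \eqref{eq_mean} follows from \eqref{eq_N}.

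By \eqref{eq_q}, $a$ is a smooth function of $q=N_{m-1+\nu}/N_{m-1}$, with positive derivative. Consider the signed measure $\Pi=\pi_{m-1+\nu}-q\,\pi_{m-1}$, which satisfies $\int\omega\dd\Pi=0$.

If $m=1$, it has a negative atom at $\xi_*=0$ and a positive density elsewhere. If $m>1$, its density is
\[
\xi^{m-2}\big((m-1+\nu)\xi^\nu-q(m-1)\big).
\]
This changes sign once, from negative to positive, at a point $\xi_*$. We have $\omega(\xi_*)>0$, because $\int\omega\dd\Pi=0$.

The same identity allows us to subtract any constant from $\varrho$. So \eqref{eq_N} gives
\[
N_{m-1}\frac{\mathrm dq}{\mathrm d\tau}=-m\int\big(\varrho-\varrho(\xi_*)\big)\,\omega\dd\Pi.
\]
When $\varrho$ is monotone, the measure $(\varrho-\varrho(\xi_*))\,\omega\,\Pi$ has constant sign. This yields the two inequalities. In case of equality $\varrho$ is constant, and the constant is $1$ by \eqref{eq_mean}.
\end{proof}

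\subsection{A maximum principle}

We now study the monotonicity of $\varrho$. For a constant $\alpha$ we set
\[
Z=-\partial_\sigma\ln Y=\chi-\xi^{\nu-1}Y,\qquad B=\frac ZY,\qquad
\Delta_\alpha=\partial_\sigma\Big(\frac{\alpha+g}Y\Big)=(\alpha+g)B-g'.
\]
Thus $\partial_\sigma\varrho=\Delta_\alpha$ at any time when $a=\alpha$. From \eqref{eq_zeta} we obtain, at fixed label,
\begin{equation}\label{eq_YZ}
\partial_\tau Y=g'Y,\qquad\partial_\tau Z=g''Y,\qquad\partial_\tau B=g''-g'B.
\end{equation}
Hence $\partial_\tau\Delta_\alpha=g'(a+g)B+(\alpha+g)(g''-g'B)-g''(a+g)$. This factorises into the central identity of the proof:
\begin{equation}\label{eq_Delta}
\partial_\tau\Delta_\alpha=(\alpha-a)\,(g''-g'B).
\end{equation}

\begin{lem}\label{lem_tip}
As $\sigma-\sigma_0\to\infty$, we have $Y\to\theta$ and $Z\to0$, uniformly in time. If $\theta>0$, we also have $\xi\to1$. Along every characteristic,
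\begin{equation}\label{eq_B}
0\le B(\tau,\sigma)\le\sup_{s\le\tau}\frac{g''}{g'}\big(\zeta(s,\sigma)\big).
\end{equation}
\end{lem}

\begin{proof}
Let $u=\sigma-\sigma_0$. On $[\sigma,\infty)$ we have $\theta\le\chi\le\theta+2/u$. Since $x_+-x=\int_\sigma^\infty y$, it follows that
\[
\theta\le\frac y{x_+-x}\le\theta+\frac2u.
\]
By \eqref{eq_psig}, $Y=(1-g)\,y/(\ell-x)$. If $\theta=0$, this gives $Y\le2/u$, while $\xi\ge c$ for $u\ge1$. If $\theta>0$, then $\ell=x_+$ and $1-\xi\le C\e^{-\theta u}$ by \eqref{eq_bounded}. In both cases $Y\to\theta$ and $Z=\chi-\xi^{\nu-1}Y\to0$.

For a fixed label, $u\to\infty$ as $\tau\to-\infty$. Integrating \eqref{eq_YZ} therefore gives
\[
Y(\tau)=\theta+\int_{-\infty}^\tau g'Y\dd s,\qquad Z(\tau)=\int_{-\infty}^\tau g''Y\dd s,
\]
and \eqref{eq_B} follows.
\end{proof}

\begin{prop}\label{prop_min}
We have $\underline a\ge0$.
\end{prop}

\begin{proof}
Suppose that $\underline a<0$. We claim that $\Delta_{\underline a}<0$ everywhere, for every marked solution. Where $\underline a+g\le0$ this is clear, since $B\ge0$ and $g'>0$.

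Now fix a label, and a time $\tau_2$ at which $\underline a+g>0$. Whenever this inequality holds, $\partial_\tau\zeta\ge\underline a+g>0$. So it persists as long as the particle exists. The times $\tau\le\tau_2$ at which it holds thus form an interval $(\tau_1,\tau_2]$, with $\tau_1\ge-\infty$.

At each time in this interval, $\zeta$ is larger than at all earlier times. By \eqref{eq_B} and Lemma \ref{lem_g}, we then have $g''-g'B\ge0$. By \eqref{eq_Delta}, $\Delta_{\underline a}$ is non-increasing on $(\tau_1,\tau_2]$.

As $\tau\downarrow\tau_1$, we have $\underline a+g\to0$. If $\tau_1$ is finite, this is continuity. If $\tau_1=-\infty$, it follows from $\partial_\tau\zeta\ge\underline a+g$, because $\zeta$ is monotone and stays above the point $\zeta_1$ where $g=-\underline a$. Since $B$ stays bounded by \eqref{eq_B}, we get $\Delta_{\underline a}\to-g'(\zeta_1)<0$. This proves the claim.

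Take a marked solution and a time at which $a=\underline a$. There $\varrho$ is strictly decreasing, so $\mathrm da/\mathrm d\tau>0$ by Proposition \ref{prop_a}. This is impossible at a minimum of $a$ on $\RR$.
\end{proof}

\begin{prop}\label{prop_max}
If $\alpha\ge\overline a$, then $\Delta_\alpha\ge0$ everywhere, for every marked solution.
\end{prop}

\begin{proof}
By Proposition \ref{prop_min}, we have $\alpha\ge0$ and $\partial_\tau\zeta\ge g>0$. Hence $\zeta\to-\infty$ and $g'\to0$ along each characteristic, as $\tau\to-\infty$.

At a point where $\Delta_\alpha<0$, Lemma \ref{lem_g} gives
\[
B<\frac{g'}{\alpha+g}\le\frac{g'}g\le\frac{g''}{g'}.
\]
So $\partial_\tau\Delta_\alpha\ge0$ there, by \eqref{eq_Delta}. If $\Delta_\alpha(\tau_2,\sigma)<0$, it follows that $\Delta_\alpha(\tau,\sigma)\le\Delta_\alpha(\tau_2,\sigma)$ for all $\tau\le\tau_2$. This contradicts $\Delta_\alpha\ge-g'\to0$.
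\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rigid}]
Consider a marked solution and a time at which $a=\overline a$. There $\mathrm da/\mathrm d\tau=0$, and $\varrho$ is non-decreasing by Proposition \ref{prop_max}. Proposition \ref{prop_a} gives $\varrho\equiv1$, that is
\begin{equation}\label{eq_contact}
Y=\overline a+g.
\end{equation}
We let $\sigma\to\infty$ and use Lemma \ref{lem_tip}. This yields $\overline a\le\theta$, hence $0\le\underline a\le\overline a\le\theta$.

If $\theta=0$, then $a=0=\overline a$ for all marked solutions and all times. So \eqref{eq_contact} always holds.

If $\theta>0$, take any marked solution and any time. By Proposition \ref{prop_max} with $\alpha=\theta$, the function $(\theta+g)/Y$ is non-decreasing in $\sigma$. By Lemma \ref{lem_tip}, it tends to $1$ as $\sigma\to\infty$. Therefore
\[
\varrho=\frac{a+g}Y\le\frac{\theta+g}Y\le1,
\]
and \eqref{eq_mean} forces equality throughout.

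In both cases $a\equiv\theta$ and $\varrho\equiv1$. Thus $\omega$ is a multiple of $W_\theta$ on its support. This support is all of $[0,1]$, since $\omega$ tends to $0$ at its end. The mass constraint gives $\omega=W_\theta$. Finally $\dot\ell=\ell_\theta$ by \eqref{eq_psig}, and $\ell(0^+)=0$. Hence $\ell=\ell_\theta t$ and $\kappa=(1+\dot\ell)\ell^{-\nu}=\kappa_\theta t^{-\nu}$.
\end{proof}

\section{Convergence towards the equilibrium $W_\theta$}\label{sec_conv}

\subsection{The LSW equation: $\delta=0$}

The proof below uses only \eqref{eq_A}, which holds when $\delta=0$.

\begin{proof}[Proof of Theorem \ref{thm_main}]
An eternal solution is determined by $\kappa$ and its tail function. By Proposition \ref{prop_compact} and Theorem \ref{thm_rigid}, the whole family \eqref{eq_scaling} therefore converges as $\lambda\to\infty$. At $t=1$ this gives $\lambda^\nu\kappa(\lambda)\to\kappa_\theta$. It also gives, for each $u\ge0$,
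\[
\frac{x_u(\lambda)}{\ell_\theta\lambda}\to\xi_u,\qquad(\ell_\theta\lambda)^m\,\e^{-m(\sigma_0(\lambda)+u)}\to W_\theta(\xi_u),
\]
where $u\mapsto\xi_u$ is an increasing bijection from $[0,\infty)$ onto $[0,1)$.

By \eqref{eq_label} and \eqref{eq_wmu}, the non-increasing functions $\xi\mapsto(\ell_\theta t)^mw(t,\ell_\theta t\,\xi)$ then converge to $W_\theta$ at every $\xi\ge0$. The limit is continuous and compactly supported, so the convergence is uniform. Convergence in $L^1(\xi^{m-1}\mathrm d\xi)$ follows from $M_m\to1$ and Scheff\'e's lemma.

It remains to consider $x_+(t)$ when $x_+^0<\infty$. The above shows that $\liminf x_+(t)/t\ge\ell_\theta$.

If $\theta>0$, then \eqref{eq_dist} and \eqref{eq_K} give $x_+-x_u\le Ct\,\e^{-\theta u/2}$ for large $t$. Letting $t\to\infty$ and then $u\to\infty$, we obtain $\limsup x_+(t)/t\le\ell_\theta$.

If $\theta=0$, the function $X=x_+/t$ solves $t\dot X=t^\nu\kappa\,X^\nu-1-X$. The strictly concave function $\kappa_0X^\nu-1-X$ has a double zero at $\ell_0$. Given $\eta>0$, we thus have $t\dot X\le-c_\eta<0$ whenever $X\ge\ell_0+\eta$ and $t$ is large. Hence $\limsup X\le\ell_0$.
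\end{proof}

\subsection{Finite supersaturation: $\delta>0$}\label{ssec_LS}

Here $\kappa$ is no longer equal to $\kappa_*$. We show that it relaxes to $\kappa_*$ much faster than the sizes evolve.

\begin{proof}[Proof of Theorem \ref{thm_LS}]
The assumption on $x_+$ ensures that $f(t)\neq0$ for all $t$. So Lemmas \ref{lem_die}, \ref{lem_dist} and \ref{lem_shape} apply, and it is enough to prove \eqref{eq_A}. By \eqref{eq_mass} and the conservation law,
\begin{equation}\label{eq_relax}
\dot\kappa=-\gamma\,(\kappa-\kappa_*),\qquad\gamma=\frac m\delta M_{m-1+\nu}.
\end{equation}

There are arbitrarily large times at which $\delta\kappa\le\frac12$. Otherwise a particle larger than $(2\delta)^{1/\nu}$ at a late time would survive forever, against Lemma \ref{lem_die}.

At large times such that $M_m\ge\frac14$, estimate \eqref{eq_mom} gives $x_1\asymp\e^{\sigma_0}$ and $\kappa_*\le C\e^{-\nu\sigma_0}<1/(4\delta)$. By \eqref{eq_relax}, $\delta\kappa$ cannot cross the level $\frac12$ upwards at such a time. For all large $t$ we therefore have $M_m\ge\frac12$, and
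\[
x_1\asymp\e^{\sigma_0}\to\infty,\qquad\kappa_*\to0,\qquad\gamma\asymp x_1^{\nu-1}.
\]
By \eqref{eq_shape}, $\gamma\ge c\,\dot\sigma_0$, so that $\int^\infty\gamma\dd t=\infty$. It follows from \eqref{eq_relax} that $\kappa\to0$, and hence $M_m\to1$.

Let $\tilde\kappa=I_{m-1}/I_{m-1+\nu}$, which is equivalent to $\kappa_*$ by \eqref{eq_mom}. We have $\dot x_u=\kappa x_u^\nu-1+\dot\sigma_0y_u$. For $0<j\le m$ this gives
\[
\dot I_j=jm\int_0^\infty\big(\kappa x_u^{j-1+\nu}-x_u^{j-1}\big)\e^{-mu}\dd u+m\,\dot\sigma_0I_j.
\]
By Lemma \ref{lem_shape}, $\frac12\min(u,1)\le x_u/x_1\le3\e^{u/2}$ and $\dot\sigma_0\le2/x_1$. Thus
\[
\frac{|\dot I_j|}{I_j}\le C\big(\kappa x_1^{\nu-1}+x_1^{-1}\big)=o(\gamma).
\]
This also holds for $j=0$, since $I_0=1$. The ratio $R=\kappa/\tilde\kappa$ therefore satisfies
\[
\dot R=-\gamma\big((1+o(1))R-1+o(1)\big).
\]
As $\int^\infty\gamma\dd t=\infty$, we conclude that $R\to1$. This proves \eqref{eq_A}.
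\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_LS}]
In the reference case, $\ell_0=\frac12$ and $\kappa_0^3=\frac{27}4$. For $\xi=r^3$, the integral in \eqref{eq_W} equals
\[
\int_0^r\frac{3s^2\dd s}{(1-s)^2(2+s)}=\frac r{1-r}+\frac53\ln(1-r)+\frac43\ln\Big(1+\frac r2\Big).
\]
It remains to apply Theorems \ref{thm_main} and \ref{thm_LS}.
\end{proof}

\section{Future developments}

Our argument goes through compactness and gives no rate of convergence. A rate would require a quantitative form of \textbf{(H1)} or \textbf{(H2)}. For unbounded supports, the formal analysis of \cite{LS,Ve} predicts logarithmic corrections, which remain to be justified.

Data with a power-law tail at infinity are not covered. For them $z''/z'$ has a positive limit, and the argument of Lemma \ref{lem_dist} no longer determines the value of $\chi$ on the largest particles.

The LSW equation also governs large clusters in the Becker--D\"oring model \cite{Ni}, where diffusion in size is expected to select $W_0$. Theorem \ref{thm_rigid} makes no reference to the origin of an eternal solution. The selection problem would thus be solved by showing that the scaling limits of that model satisfy Definition \ref{def_eternal} with $\theta=0$. We have not done this.

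\end{document}
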